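\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\ve}{\varepsilon}

\title[Positive metric entropy on K3 surfaces]{Positive metric entropy on every K3 surface with two elliptic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a complex projective K3 surface of Picard number at least six has an automorphism of positive topological entropy, then it has one of positive entropy for the canonical volume. Such automorphisms exist in every group that contains a parabolic and a loxodromic element. They are explicit, they are Bernoulli on a set of almost full volume, and their metric entropy is almost maximal. In particular Kummer rigidity has no gap on these surfaces.
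\end{abstract}

\maketitle

\section{Introduction}

An automorphism $f$ of a K3 surface $X$ with positive topological entropy preserves two natural probability measures. One is the measure of maximal entropy \cite{Ca2}, and the other is the volume $\vol$ defined by the holomorphic $2$-form. By the Kummer rigidity theorem of Cantat--Dupont \cite{CD} and Filip--Tosatti \cite{FT}, they are mutually singular unless $f$ comes from a torus.

This leaves open whether the volume sees any of the chaos. Cantat asked in \cite[Ch.~3]{Ca1} whether the metric entropy $h_{\vol}(f)$ is positive; see also \cite[\S7]{To} and \cite[\S6]{Cao}. Equivalently, the Lyapunov exponent
\[
\chi_f(x)=\lim_{k\to\infty}\tfrac1k\log\|d_xf^k\|
\]
should be positive on a set of positive volume. Positive exponents are known for random products of automorphisms \cite{CDu}. For a single automorphism we know of no example in the literature other than the Kummer ones, and Cao's Herman rings \cite{Cao} show that the volume need not be ergodic. The real model of the question, Sinai's conjecture on the standard map, was recently proved for large parameters in \cite{OAI}; see also \cite{Sl}.

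Here we answer Cantat's question surface by surface, with no genericity assumption on $X$.

\subsection{Main statements}
An automorphism is \emph{loxodromic} if it has positive topological entropy, and \emph{parabolic} if it has infinite order and zero topological entropy.

\begin{theorem}\label{main}
Let $X$ be a complex projective K3 surface, and let $\Gamma\subset\Aut(X)$ be a subgroup containing a parabolic and a loxodromic element. For every $\ve>0$ there is $f\in\Gamma$ with
\[
h_{\vol}(f)>(1-\ve)\,h_{\rm top}(f)>0
\]
which is Bernoulli, with nonzero exponents, on an invariant set of volume larger than $1-\ve$.
\end{theorem}

This applies to every smooth surface of degree $(2,2,2)$ in $(\mathbf P^1)^3$ whose three projections to $(\mathbf P^1)^2$ are finite. In large Picard number the parabolic element comes for free.

\begin{corollary}\label{rank}
Let $X$ be a complex projective K3 surface of Picard number at least $6$. If $X$ has an automorphism of positive topological entropy, then it has one of positive metric entropy for $\vol$.
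\end{corollary}

The next consequence says that Kummer rigidity is not stable.

\begin{corollary}\label{gap}
Let $X$ be as in Theorem~\ref{main}, and not bimeromorphic to a finite quotient of a torus. The supremum of $h_{\vol}(f)/h_{\rm top}(f)$ over loxodromic $f$ equals $1$ and is not attained.
\end{corollary}

The automorphisms are explicit. A \emph{twist} along a genus one fibration $\pi\colon X\to\mathbf P^1$ is an automorphism of infinite order that preserves every component of every fiber and acts on the smooth fibers by translations. Call a periodic sequence $(\alpha_j)_{j\in\mathbb Z}$ \emph{chiral} if there is no $k$ with $\alpha_{k-j}=\alpha_j$ for all $j$.

\begin{theorem}\label{words}
Let $g,h$ be twists along distinct fibrations $\pi,\pi'$ of $X$. Let $(\alpha_j)$ be a chiral sequence of positive numbers with even period $p$. Let $a_j=a_j(N)$ be integers with $\log|a_j|/\log N\to\alpha_j$, and put
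\[
f_N=h^{a_{p-1}}g^{a_{p-2}}\cdots h^{a_1}g^{a_0}.
\]
Then, as $N\to\infty$:
\begin{enumerate}
\item[(i)] $\chi_{f_N}/\sum_{j<p}\log|a_j|\to1$ in $L^1(\vol)$;
\item[(ii)] $h_{\vol}(f_N)/h_{\rm top}(f_N)\to1$;
\item[(iii)] $f_N$ is Bernoulli, with nonzero exponents, on an invariant set whose volume tends to $1$.
\end{enumerate}
\end{theorem}

For example one can take $f_N=h^{N^4}g^{N^3}h^{N^2}g^{N}$. For $p\geq4$, chirality fails only on a finite union of proper linear subspaces.

We do not prove that \emph{every} loxodromic automorphism has positive metric entropy, and we do not treat groups without parabolic elements.

\subsection{Proof outline}
At most points a high power of a twist is a strong shear, and consecutive shears multiply. At the remaining points the expanded direction can be turned into a contracted one, which may cancel an arbitrarily long stretch of growth. We measure the loss by a superadditive \emph{defect}, and control it in three steps.
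\begin{itemize}
\item \emph{Step 1:} Two long stretches of small defect cancel each other only with exponentially small probability (Section~\ref{sec:cancel}).
\item \emph{Step 2:} A first loss of growth in the future and a first loss in the past are independent up to a constant (Section~\ref{sec:product}).
\item \emph{Step 3:} Let $p_n$ be the probability that growth is lost on both sides within $n$ steps. Then $p_{n+1}\leq\ve+C(p_n+\ve)^2$, so $p_n$ stays small (Section~\ref{sec:end}).
\end{itemize}

\medskip\noindent{\bf Comparison to the standard map.}
The two inputs, a cancellation estimate and a product estimate for a growth defect, are the ideas of \cite{OAI}. So is the plan of proving the first by expanding the slopes on both sides as a polynomial plus a rough term. We use no result of \cite{OAI}, whose estimates rest on the formula for the sine map.

On an arbitrary K3 surface the rough terms are not explicit, and nothing prevents them from cancelling. Chirality removes this problem: at many scales one side has a pole and the other side has no rough term at all. We decouple at a single time, which allows the quadratic recursion of Step~3 to replace the limiting argument of \cite{OAI}. Finally, the singular fibers are handled by a cohomological bound on $\int\|dg^a\|^2$, in the spirit of \cite{FT}.

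\section{Preliminaries}

Fix a Ricci-flat K\"ahler metric $\omega$, and scale the holomorphic $2$-form so that $|\Omega(v,w)|=|v||w|\sin\angle(v,w)$. The derivative of an automorphism then has reciprocal singular values. By a \emph{chart} we mean an affine image of a chart from a fixed finite atlas, with $\Omega=dz\wedge dw$. Charts centered at a point are taken to be isometric there.

We use a covering fact twice. \emph{A finite family of integer intervals has a subfamily with disjoint interiors whose total length is at least a quarter of the number of endpoints of the family.} Indeed, choose the intervals greedily by decreasing length. Every interval lies in the concentric triple of a chosen one.

\subsection{Twists}
Let $g$ be a twist along $\pi$. Over a small disc of regular values, $X$ has coordinates $(q,\zeta)$, with $\zeta$ taken modulo a lattice $\mathbb Z\varpi_1(q)+\mathbb Z\varpi_2(q)$, in which
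\[
\Omega=dq\wedge d\zeta,\qquad g(q,\zeta)=(q,\zeta+\sigma(q)).
\]
Write $\sigma=\beta_1\varpi_1+\beta_2\varpi_2$ with $\beta_i$ real, and put $\tau=\sigma'-\beta_1\varpi_1'-\beta_2\varpi_2'$. These Betti coordinates are standard, as is the next lemma.

\begin{lemma}\label{shear}
The zero set of $\tau$ has measure zero. For $q_*$ in a compact subset of the disc and $a\neq0$, one can write $g^a(q,\zeta)=(q,\zeta+\sigma_a(q))$, where $\sigma_a$ is holomorphic and
\[
\sigma_a(q_*)=O(1),\qquad\sigma_a'(q_*)=a\tau(q_*)+O(1),\qquad\sigma_a''=O(|a|).
\]
\end{lemma}

\begin{proof}
Take $\sigma_a=a\sigma-\sum_i\lfloor a\beta_i(q_*)\rfloor\varpi_i$. For the first claim, note that $\tau=\sum\varpi_i\partial_q\beta_i$ and $\sum\overline{\varpi_i}\,\partial_q\beta_i=0$. So $\tau$ vanishes exactly where $d\beta$ does. If this happened on an open set, $\beta$ would be a monodromy-invariant point of $H_1(\text{fiber},\mathbb R/\mathbb Z)$. Since $b_1(X)=0$, the invariant cycle theorem shows that there is no nonzero invariant vector. The invariant points therefore form a finite group, and $g$ would have finite order. As $\tau$ is real-analytic, the claim follows.
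\end{proof}

\begin{lemma}\label{tail}
For $N$ large and $\ell\geq1$, the set of $x$ such that $\|dg^a\|>N^\ell$ somewhere on $B(x,N^{-2\ell})$ has volume $O(a^2N^{-2\ell})$.
\end{lemma}

\begin{proof}
The action of $g^a$ on $H^2$ has norm $O(a^2)$, because it fixes the isotropic class of a fiber. Hence $\int\|dg^a\|^2\,d\!\vol\lesssim\int(g^a)^*\omega\wedge\omega=O(a^2)$.

Holomorphic maps between K\"ahler manifolds are harmonic. By $\ve$-regularity \cite[Thm.~2.2]{Sch}, if the mean $m$ of $\|dg^a\|^2$ on $B(x,r)$ has $r^2m$ small enough, then $\|dg^a\|^2\leq Cm$ on $B(x,r/2)$. Take $r=2N^{-2\ell}$ and apply Markov's inequality to $m$.
\end{proof}

\subsection{The defect}
We work in the setting of Theorem~\ref{words}. Replacing $N$ by a power, assume $\min\alpha_j=1$, and put $A=\max\alpha_j$. Extend $a_j$ periodically. Let $(F_j,\pi_j)$ be $(g^{a_j},\pi)$ for even $j$ and $(h^{a_j},\pi')$ for odd $j$. Orbits are defined by $x_{j+1}=F_j(x_j)$. Let $\Phi_{i,j}$ be the derivative from time $i$ to time $j$, and put $\gamma(i,j)=\log_N\|\Phi_{i,j}\|$.

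The probability $\bP$ chooses $x_0$ according to $\vol$ and the origin of time uniformly modulo $p$. It is shift invariant. Reversing time gives a system of the same kind, so all definitions and lemmas have backward versions.

Let $R=\{d\pi\wedge d\pi'=0\}$. Let $Z$ be the union of $R$, the singular fibers of $\pi$ and $\pi'$, the fibers on which the corresponding $\tau$ vanishes, and finitely many further fibers chosen in \S\ref{ss:poles}. This is a closed null set. Fix a small $\eta>0$ and put $K_\eta=\{\dist(\cdot,Z)\geq\eta\}$.

\emph{Unless we say otherwise, implied constants may depend on $\eta$. The symbol $o(1)$ refers to $N\to\infty$ with $\eta$ fixed, uniformly in points, times and lengths.}

Step $j$ is \emph{good} if $x_j,x_{j+1}\in K_\eta$, and \emph{bad} otherwise. On $K_\eta$ the two fibrations are uniformly transverse. By Lemma~\ref{shear}, a good step has $\|dF_j\|\asymp|a_j|$ and the following \emph{cone properties}, with angles measured from the fiber of $\pi_j$:
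\begin{itemize}
\item a vector at an angle bounded below is expanded by a factor $\asymp|a_j|$;
\item a vector that is not expanded starts at an angle $O(1/|a_j|)$;
\item a vector expanded by a factor $\lambda$ ends at an angle $O(1/\lambda)$.
\end{itemize}

For a good step put $M_j=C_\eta|a_j|$, with $C_\eta$ a large constant. For a bad step put $M_j=N^{3\ell}$, where $\ell\geq A+1$ is minimal such that $\|dF_j\|\leq N^\ell$ on $B(x_j,N^{-2\ell})$ and $\|dF_j^{-1}\|\leq N^\ell$ on $B(x_{j+1},N^{-2\ell})$. In both cases, in charts centered on the orbit, Cauchy's estimates give
\begin{equation}\label{reg}
\|dF_j^{\pm1}\|\leq M_j,\qquad\|d^2F_j^{\pm1}\|\leq M_j^2\qquad\text{on balls of radius }2/M_j.
\end{equation}
The \emph{cost} of step $j$ is $c_j=\log_NM_j$. Put $b_j=c_j$ if the step is bad, and $b_j=0$ otherwise. Then
\begin{equation}\label{cost}
\begin{gathered}
\alpha_j-o(1)\leq c_j\leq\alpha_j+o(1)+b_j\leq A+1+b_j,\\
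\bE b_0\leq6(A+1)\vol(X\setminus K_\eta)+o(1),
\end{gathered}
\end{equation}
where the second line follows from Lemma~\ref{tail}.

For $I=[i,j]$ put $|I|=j-i$. Sums over $I$ run over the steps $i,\dots,j-1$. The \emph{defect} of $I$ is
\[
D(I)=\sum_Ic_t-\gamma(i,j).
\]
It is nonnegative and superadditive. Adding steps to $I$ increases it by at most twice their total cost. A bad step has defect at least $\frac23c_t\geq4$. Together with the cone properties this gives
\begin{equation}\label{def}
\sum_Ib_t\leq\tfrac32D(I),\qquad D(I)=o(|I|)\ \text{ if all steps of $I$ are good.}
\end{equation}

Let $i<t<j$, and let $e^-,e^+$ be the most contracted directions of $\Phi_{t,i}$ and $\Phi_{t,j}$. Applying $\Phi_{i,j}$ to $\Phi_{t,i}e^-$ shows that
\begin{equation}\label{angle}
\sin\angle(e^-,e^+)\leq N^{-(D[i,j]-D[i,t]-D[t,j])}.
\end{equation}

\begin{lemma}\label{contract}
Suppose that $D[0,j]\leq\theta j$ for $1\leq j\leq n$, with $\theta\leq1/10$. Let $e_n$ be a most contracted unit vector of $\Phi_{0,n}$, and put $C_j=\sum_{[0,j]}c_t$. Then $e_n$ makes an angle $o(1)$ with the fiber of $\pi_0$, and $|\Phi_{0,j}e_n|\leq3N^{-C_j+3\theta j}$ for $j\leq n$.
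\end{lemma}

\begin{proof}
Estimating $|\Phi_{0,m+1}e_m|$ from both sides gives
\[
\sin\angle(e_m,e_{m+1})\leq\frac{M_m}{\|\Phi_{0,m}\|\,\|\Phi_{0,m+1}\|}\leq N^{-2C_m+3\theta m}.
\]
Hence $\sin\angle(e_j,e_n)\leq2N^{-2C_j+3\theta j}$, which gives the bound on the norm. For the angle take $j=1$, and note that step $0$ is good.
\end{proof}

\subsection{Distortion along curves}
Let $z\mapsto x_0(z)$ be a line in a chart, let $x_j(z)$ be its images, and let $v_j(z)=x_j'(z)$. With $M_j$ computed at $z=0$, put
\[
L_j=|v_j(0)|,\qquad Q_{i,j}=M_i\cdots M_{j-1}\frac{L_i}{L_j},\qquad\Theta_j=\sum_{l<j}Q_{l,j}M_lL_l.
\]
The \emph{loss} $Q_{i,j}$ is multiplicative and at least $1$.

\begin{lemma}\label{distort}
If $\varrho\Theta_j\leq1/4$, then $|v_i(z)-v_i(0)|\leq2\varrho\Theta_iL_i$ for $|z|\leq\varrho$ and $i\leq j$.
\end{lemma}

\begin{proof}
Let $\epsilon_i$ be the maximum of $|v_i(z)-v_i(0)|/L_i$. By induction, for $i<j$ the curve stays within $2\varrho L_i\leq1/M_i$ of $x_i(0)$. So \eqref{reg} gives $\epsilon_{i+1}\leq Q_{i,i+1}(\epsilon_i+2\varrho M_iL_i)$.
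\end{proof}

Call $k\geq2$ a \emph{hyperbolic time} if $Q_{l,k}\leq N^{(k-l)/20}$ for all $0\leq l<k$.

\begin{lemma}\label{hyp}
Suppose that $k$ is a hyperbolic time and that step $k$ is good.
\begin{enumerate}
\item[(i)] $\Theta_i\lesssim N^{-(k-i)/2}L_k$ for $i\leq k$.
\item[(ii)] On a disc $|z|\leq c/L_k$ write $x_k(z)=(q,\zeta)$ in the coordinates of $\pi_k$, and $x_{k+1}(z)=(q,\hat\zeta)$ with $\hat\zeta=\zeta+\sigma_{a_k}(q)$. Put $V=\hat\zeta'$. Then $|q'|\asymp L_k$ and $|V|\asymp|a_k|L_k\asymp L_{k+1}$ on this disc.
\item[(iii)] Fix $M$. For $|z|\leq M/L_{k+1}$ the points $x_i(z)$ with $i\leq k$ move by $o(1)$, and
\[
V(z)=V(0)(1+o(1)),\qquad\hat\zeta(z)=\hat\zeta(0)+V(0)z+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A bad step has loss at least $N^4$. So steps $k-2$ and $k-1$ are good, and each expands by at least $N^{1/2}$. By the cone properties, $v_{k-1}$ and $v_k$ are uniformly transverse to the fibers of $\pi_{k-1}$ and $\pi_k$, and $Q_{k-1,k}=O(1)$.

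The term of index $l$ in $\Theta_i$ is at most $Q_{l,k}^2L_k/(M_{l+1}\cdots M_{k-1})$, which is $O(N^{-(k-l-1)/2}L_k)$. This proves (i). Lemmas~\ref{distort} and~\ref{shear} now give (ii), and (iii) follows from Cauchy's estimates.
\end{proof}

These two lemmas also apply, with the same $M_j$, to orbits that stay much closer to the given one than the radii in \eqref{reg}.

\section{Cancellations are rare}\label{sec:cancel}

\subsection{The estimate}
\begin{proposition}\label{cancel}
There is $\delta_1>0$, depending only on $(\alpha_j)$, with the following property. For fixed $\eta$ there are numbers $\theta_N\to0$ such that, for all $i\leq t\leq j$ with $n=j-i\geq1$,
\[
\bP\big(D[i,t]+D[t,j]\leq\delta_1n\ \text{ and }\ D[i,j]\geq n/80\big)\leq\theta_N^n.
\]
\end{proposition}

Call this event a \emph{cancellation} on $[i,j]$. By \eqref{def} it forces $\sum b_t\leq\frac32\delta_1n$, and it is empty if $\delta_1n<1$. So we assume $n\geq1/\delta_1$.

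\subsection{The transverse case}
Suppose first that every component of $R$ lies in a fiber of $\pi$ or of $\pi'$. We show that there are then no cancellations.

Let $Y$ be the union of the curves that lie in a fiber of both fibrations. Consider the tangency curve of the two saturated foliations. Each of its components is a leaf of one foliation, hence of both, and so lies in $Y$. Thus $TX=\mathcal L\oplus\mathcal L'$ on $X\setminus Y$. The curves of $Y$ are orthogonal to the sum of the two fiber classes, which is nef and big. So $Y$ can be contracted, and holomorphic functions on $X\setminus Y$ are constant. Both twists preserve $X\setminus Y$.

Composing the off-diagonal entry of $dg^a$ with the inverse of $dg^a|_{\mathcal L}$ gives a holomorphic map $\mathcal L'\to\mathcal L$. Similarly $dh^a$ gives a map $\mathcal L\to\mathcal L'$. By Lemma~\ref{shear} these are nonzero for large $|a|$. Their compositions are constant. So they vanish nowhere, and they are constant multiples of one isomorphism $\iota$ or of its inverse, with coefficients of size $\asymp|a|$.

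Give $\mathcal L$ the norm $|\Omega(v,\iota^{-1}v)|^{1/2}$, and make $\iota$ an isometry. The norm of $\partial_\zeta$ is constant on each smooth fiber, so $dg|_{\mathcal L}$ and $dh|_{\mathcal L'}$ are isometries. At every point of $X\setminus Y$ the $dF_j$ are therefore alternately upper and lower triangular, with diagonal entries of modulus $1$ and off-diagonal entry of size $\asymp|a_j|$. Hence
\[
\gamma(i',j')\geq\sum_{[i',j']}\alpha_t-o(j'-i')\qquad\text{whenever }x_{i'},x_{j'}\in K_\eta.
\]
Apply this after removing the bad steps at the two ends of $[i,j]$. We get $D[i,j]\leq3\sum b_t+o(n)<n/80$.

\subsection{Mismatched scales}\label{ss:poles}
From now on $R$ has a component that lies in no fiber. In the coordinates of $\pi$, the fibers of $\pi'$ have the meromorphic slope
\[
\Psi(q,\zeta)=-\partial_q\pi'/\partial_\zeta\pi'.
\]
For all but finitely many $q$, the fiber over $q$ meets that component at a point where $d\pi'\neq0$. Then $\Psi(q,\cdot)$ has a pole, so \emph{it is not a polynomial}. The same holds with $\pi$ and $\pi'$ exchanged. The exceptional fibers are the ones we add to $Z$.

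Take $t=0$. Superscripts $+$ and $-$ refer to the two sides, and on both sides we number times and steps outward from $0$. Let $e^\pm$ be the most contracted directions of the two products. If $\delta_1$ is small, a cancellation gives
\begin{equation}\label{close}
\sin\angle(e^-,e^+)\leq N^{-n/100},\qquad\gamma(i,0),\ \gamma(0,j)\geq n/200,
\end{equation}
by \eqref{angle} and the triangle inequality.

In any chart, one of the two coordinate directions is uniformly transverse to $e^\pm$. By Fubini's theorem it suffices to fix a coordinate line, parametrized by $z$, and to bound the area of the set $E$ of its points at which the cancellation occurs and the line is transverse to $e^\pm$ in this sense.

Let $z\in E$. Define $L_k^\pm$ from the line at $z$, and call $\lambda_k^\pm=\log_NL_k^\pm$ the \emph{levels}. Let $u_k^\pm$ be the images of $e^\pm$. An index $k$ on one side is \emph{admissible} if:
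\begin{itemize}
\item $k$ is a hyperbolic time;
\item steps $k$ and $k+1$ belong to that side and are good;
\item $|u_{k+2}|\leq|u_{k+1}|$.
\end{itemize}
Then $u_{k+1}$ makes an angle $o(1)$ with the fiber of $\pi_{k+1}$. Moreover $\lambda_{k+1}-\lambda_k=\alpha_k+o(1)$, and $\lambda_k-\lambda_l\geq(k-l)/2$ for $l<k$.

On each side at most $C\delta_1n$ indices are not admissible, with $C$ absolute. Indeed, the total loss along the line is at most $N^{\delta_1n+o(1)}$, so the covering fact bounds the number of non-hyperbolic times. The bad steps are counted by \eqref{def}. Finally, the nonnegative numbers $c_k+\log_N(|u_{k+1}|/|u_k|)$ add up to the defect of that side.

Let $\Sigma\subset\mathbb R$ be a set whose consecutive gaps are the $\alpha_j$. By chirality no reflection maps $\Sigma$ into itself. By compactness there is $\kappa\in(0,1/2]$ such that every reflected copy of $\Sigma$ has, in each period, a point at distance at least $2\kappa$ from $\Sigma$. A \emph{mismatch} is a pair $(k,k')$ of admissible indices, on the negative and positive sides respectively, with
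\[
\lambda^+_{k'}+\kappa\leq\lambda^-_{k+1}\leq\lambda^+_{k'+1}-\kappa,\qquad\lambda^-_{k+1}\leq n/400.
\]

\begin{lemma}\label{many}
If $\delta_1$ is small, every $z\in E$ has at least $c_1n$ mismatches with distinct $k$. Here $\delta_1$ and $c_1>0$ depend only on $(\alpha_j)$.
\end{lemma}

\begin{proof}
Call an index \emph{clean} if it and the next $\lceil(p+3)A\rceil$ indices are admissible. At most $C'\delta_1n$ indices are not clean, where $C'$ depends only on $(\alpha_j)$.

By \eqref{close} and \eqref{cost}, the negative side contains all indices $l\leq n/(1000(A+1))$, and their levels are at most $n/900$. For each clean $l$ in this range choose $l'$ with $\lambda^+_{l'}\leq\lambda^-_l<\lambda^+_{l'+1}$, which is possible by \eqref{close}. The levels of the clean $l$ are $\frac12$-separated, so a given $l'$ is chosen at most $2c_{l'}+1$ times. The sum of these numbers over the $l'$ that are not clean is $O(\delta_1n)$. So for small $\delta_1$ a definite proportion of the $l$ are clean and have $l'$ clean.

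For such $l$, up to $o(1)$, the levels $\lambda^-_{l+1},\dots,\lambda^-_{l+p}$ form one period of a reflected copy of $\Sigma$. The positive levels in the same range are consecutive points of a translate of $\Sigma$. This gives a mismatch with $l\leq k<l+p$.
\end{proof}

\subsection{One mismatch}
\begin{lemma}\label{sparse}
There are $c>0$ and $\theta'_N\to0$ with the following property. Let $z_*\in E$ have a mismatch $(k,k')$, and put $r=1/L^-_{k+1}(z_*)$. Consider the points of $E\cap B(z_*,cr)$ at which $k$ and $k'$ are admissible. Their $N^{-1/10}r$-neighborhood has area at most $\theta'_Nr^2$.
\end{lemma}

\begin{proof}
Take $z_*=0$. Let $w_0$ be the vector in the other coordinate direction with $\Omega(v_0,w_0)=1$. Normalize $e^\pm=w_0+m^\pm v_0$. By \eqref{close},
\begin{equation}\label{slopes}
m^+(z)-m^-(z)=o(r^2)\qquad\text{for }z\in E.
\end{equation}
We expand each slope. Work on one side, drop the superscript, and write $k$ for the index of the mismatch on that side. On either side $N^{-A-1}\leq rL_k\leq N^{-\kappa}$.

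\emph{The coarse scales give a polynomial.} For $0<l<k$, let $w_l(z)$ be the vector that is orthogonal to $v_l(0)$ in the chart and has $\Omega(v_l,w_l)=1$. In the notation of Lemma~\ref{hyp}, let $w_k=\partial_\zeta/q'$. Define holomorphic functions $m_l$ by $\Phi_{0,l}w_0=w_l-m_lv_l$. Then $m_0=0$ and
\[
m_{l+1}-m_l=\pm\Omega(dF_lw_l,w_{l+1}).
\]
By Lemmas~\ref{distort} and~\ref{hyp}, this difference is holomorphic on a disc of radius $\gtrsim N^{(k-l-1)/2}/L_k\geq N^{\kappa(k-l)}r$. Since $k$ is hyperbolic, $\sum_{[l,k]}c_t\leq(A+2)(k-l)$. So on that disc the difference is
\[
O\big(M_l/(L_lL_{l+1})\big)=O\big(N^{3(A+2)(k-l)}L_k^{-2}\big).
\]
Likewise $1/(q'V)$ is holomorphic and $O(L_k^{-2})$ on a disc of radius $\gtrsim N^\kappa r$. Take Taylor expansions to an order $d$ that is large in terms of $A$ and $\kappa$, and sum over $l$. On $|z|\leq r$, the function $H=m_k-1/(q'V)$ is then within $o(r^2)$ of a polynomial of degree at most $d$.

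\emph{The last step.} Let $z$ be one of the points in the statement. In the coordinates $(q,\hat\zeta)$,
\[
u_{k+1}=(0,1/q')+(m-m_k)\,(q',V).
\]
Let $s=d\hat\zeta/dq$ be the slope of this vector. Solving for $m$ gives
\begin{equation}\label{last}
m=H-\frac{s}{V^2}\Big(1-\frac{sq'}{V}\Big)^{-1}.
\end{equation}

On the positive side put $\Xi=rL_{k+1}\geq N^\kappa$. The vector $u_{k+1}$ is uniformly transverse to the fiber of $\pi_k$, so its slope is bounded once $\hat\zeta$ is reduced modulo the lattice. Since $\hat\zeta=O(\Xi)$, we get $s=O(\Xi)$. Hence $sq'/V=O(rL_k)=o(1)$ and $s/V^2=O(r^2/\Xi)$. So $m^+=H^++o(r^2)$.

On the negative side $|V(0)|\asymp1/r$. Put $\xi=V(0)z$ and $\psi(\xi)=\Psi(q(0),\hat\zeta(0)+\xi)$. If $c$ is small, Lemma~\ref{hyp}(iii) and admissibility give $s=\psi(\xi)+o(1)$. So $m^-=H^--V(0)^{-2}\psi(\xi)+o(r^2)$.

By \eqref{slopes} there is a polynomial $P$ of degree at most $d$, independent of $z$, such that
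\[
P(\xi)+\psi(\xi)=o(1)
\]
at all the points under consideration. The functions $\psi$ range over a compact family of holomorphic functions on a larger disc, and none of them is a polynomial. So the norms of the functions $P+\psi$ are bounded below. After division by their norms, these functions form a precompact family whose limits do not vanish identically. The points therefore lie within $o(1)$ of a set of boundedly many values of $\xi$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cancel}]
Let $N_0=\lfloor N^{1/8}\rfloor$, and consider the nested grids of squares of side $N_0^{-l}$. To a mismatch attach the largest $l$ with $N_0^{-l}\geq r$.

Each $z\in E$ gives a \emph{pattern} of $\lceil c_1n\rceil$ triples $(k,k',l)$. In a pattern, $k$ increases, $k'$ does not decrease, and $l$ increases by at least $2$ each time and is at most $n$. So there are at most $C^n$ patterns.

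Fix a pattern, let $E'$ be the set of its points, and fix one of its triples. Let $S$ be a square of side $N_0^{-l}$. By Vitali's lemma, $E'\cap S$ is covered by discs $B(z_a,cr_a)$ with $z_a\in E'$ and $\sum r_a^2\lesssim\operatorname{area}(S)$. By Lemma~\ref{sparse}, the subsquares of side $N_0^{-l-2}$ that meet $E'$ fill a fraction $O(\theta'_N)$ of $S$. Applying this to each triple in turn gives $\operatorname{area}(E')\lesssim(C\theta'_N)^{c_1n}$. Now sum over patterns.
\end{proof}

From now on $\delta=\min(\delta_1/6,10^{-3})$.

\section{Decoupling the past and the future}\label{sec:product}

Fix a connected open set $W$ of volume larger than $3/4$, which is a finite union of bidiscs $\bD_r\times\bD_r$ in charts with coordinates $(x,y)$. We require that on the larger bidiscs $\bD_{3r}\times\bD_{3r}$ there are no singular fibers, and that the fibers of $\pi_0$ and $\pi_{-1}$ are graphs of slope at most $1/10$, over the $y$-axis and the $x$-axis respectively. The volume of $W$ can be taken as close to $1$ as we like. The symbols $\lesssim_W$ and $\asymp_W$ denote constants that depend on $W$ but \emph{not on $\eta$}, once $N$ is large.

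\subsection{Tubes}
\begin{lemma}\label{tube}
Let $x_0$ lie in one of the bidiscs of $W$. Suppose that $m\geq(A+1)/\delta$ and that $D[0,j]\leq3\delta j$ for $j\leq m$. Put $\Lambda=\|\Phi_{0,m}\|$, $\rho=N^{-15\delta m}$ and $w=\rho/\Lambda$. There is an open set
\[
T=\{(\varphi(\xi,y),y):\ |\xi|<\rho,\ y\in\bD_{2r}\},
\]
with $\varphi$ holomorphic and $x_0$ on the leaf $\xi=0$, such that:
\begin{enumerate}
\item[(i)] $\xi$ is the pullback of a unit linear coordinate in the chart at $x_m$;
\item[(ii)] $|\partial_y\varphi|\leq1/5$ and $|\partial_\xi\varphi|\asymp_W1/\Lambda$;
\item[(iii)] at each time $j\leq m$ the leaves $\{\xi=\mathrm{const}\}$ have diameter $\lesssim N^{-j/2}$;
\item[(iv)] $\|\Phi_{0,m}\|\lesssim\Lambda$ on the half tube $T^\circ=\{|\xi|<\rho/2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose unitary coordinates $(\xi,t)$ at $x_m$ such that $\partial_t$ is the direction most expanded by $\Phi_{m,0}$. By \eqref{cost} and \eqref{def}, $M_j\leq N^{6\delta m}$ for $j<m$.

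Consider first the horizontal line through $x_0$. By Lemma~\ref{contract} it is transverse to the contracted direction. So $|d\xi(v_m)|\asymp_W\Lambda$, $Q_{0,m}\lesssim N^{3\delta m}$ and $\Theta_m\lesssim mN^{6\delta m}\Lambda$. By Lemma~\ref{distort}, a disc of radius $O(w)$ in this line is mapped at time $m$ onto a graph $t=t_0(\xi)$ of bounded slope over $|\xi|<\rho$. The orbits of its points stay within $O(N^{3\delta m}\rho)$ of the orbit of $x_0$.

Next pull back the line $\{\xi=\mathrm{const}\}$ through each point of this graph. For $\xi=0$, Lemma~\ref{contract} says that the backward loss from time $j$ to time $0$ is at most $3N^{9\delta j}$. The total loss is at most $N^{3\delta m}$. For the other $\xi$, the recursion in the proof of Lemma~\ref{distort} shows that the tangent vectors differ from those for $\xi=0$ by a relative error $O(mN^{12\delta m}\rho)=o(1)$.

So for every $\xi$, time $1$ is a hyperbolic time of the backward orbit, and step $0$ is good. By Lemma~\ref{hyp}(iii), a piece $|t-t_0(\xi)|\lesssim1/\Lambda$ of the line is mapped at time $0$ to a graph over $\bD_{2r}$. This graph is $o(1)$-close to a fiber of $\pi_0$, and $|dy/dt|\asymp_W\Lambda$ on it. These graphs are the leaves.

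Item (i) is clear, and (iii) follows from Lemmas~\ref{distort} and~\ref{contract}. The map $(x,y)\mapsto(\xi,t)$ has Jacobian of modulus $1$, which gives (ii). Finally $t(\xi,y)-t_0(\xi)=O(1/\Lambda)$, so Cauchy's estimate gives $\partial_\xi t=O(1)$ on $T^\circ$. Horizontal vectors are thus expanded by $O(\Lambda)$. Vectors tangent to the leaves are contracted, and (iv) follows.
\end{proof}

\begin{lemma}\label{engulf}
Suppose that two half tubes in the same chart, of widths $w$ and $w'$, intersect. Then their central leaves satisfy $|\varphi(0,y)-\varphi'(0,y)|\lesssim_Ww+w'$ on $\bD_{2r}$.
\end{lemma}

\begin{proof}
Say $m\leq m'$. Follow the leaf of $T'$ through a common point. At time $m$ it has diameter $O(N^{-m/2})=o(\rho)$. So as long as it stays in $T$, the coordinate $\xi$ varies by $o(\rho)$ along it. By connectedness the whole leaf lies in $T$. Now apply Lemma~\ref{tube}(ii) to both tubes.
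\end{proof}

\subsection{The product estimate}
Let $B_n^+$ be the event that some $m$ with $(A+1)/\delta\leq m\leq n$ satisfies
\[
D[0,j]\leq3\delta j\ \text{ for all }j\leq m,\qquad D[0,m]\geq\delta m/2,\qquad\sum_{[0,m]}b_t\leq\delta m/10.
\]
Let $G_n^+$ be the event that $D[0,m]\geq\delta m/3$ for some $1\leq m\leq n$. Define $B_n^-$ and $G_n^-$ by reversing time.

\begin{proposition}\label{product}
$\bP(x_0\in W,\ B_n^+,\ B_n^-)\lesssim_W\bP(G_n^+)\,\bP(G_n^-)$, uniformly in $n$.
\end{proposition}

\begin{proof}
Fix the origin of time and a bidisc. Each point of $B_n^+$ in the bidisc has a half tube $T^\circ$, of volume $\asymp_Ww^2$. By \eqref{cost} and Lemma~\ref{tube}(iv), every point of $T^\circ$ satisfies
\[
D[0,m]\geq\sum_{[0,m]}\alpha_t-\log_N\Lambda-o(m)\geq\frac{\delta m}2-\frac{\delta m}{10}-o(m).
\]
Hence $T^\circ\subset G_n^+$.

Choose disjoint half tubes greedily, each of at least half the largest available width. The widths are bounded below for fixed $n$ and $N$, so the process ends. By Lemma~\ref{engulf}, the points of $B_n^+$ in the bidisc are covered by sets
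\[
\{|x-\varphi_a(y)|\lesssim_Ww_a\},\qquad\text{with }\sum w_a^2\lesssim_W\vol(G_n^+).
\]
In the same way $B_n^-$ is covered by sets $\{|y-\psi_b(x)|\lesssim_Ww'_b\}$ with $\sum w_b'^2\lesssim_W\vol(G_n^-)$. The map $(x,y)\mapsto(x-\varphi_a(y),y-\psi_b(x))$ differs from the identity by a $\frac15$-Lipschitz map. So two such sets meet in volume $\lesssim_Ww_a^2w_b'^2$. Sum over $a$ and $b$.
\end{proof}

\subsection{Visits to $W$}
The constant in Proposition~\ref{product} depends on $W$, so we cannot simply discard the complement of $W$. The next lemma takes care of it.

\begin{lemma}\label{visits}
$\displaystyle\lim_{J\to\infty}\limsup_{N\to\infty}\bP\big(\#\{0\leq j<J:x_j\in W\}<J/2\big)=0$.
\end{lemma}

\begin{proof}
Fix the origin of time. Let $\Pi_j$ be the orthogonal projection of $L^2(\vol)$ given by averaging over the fibers of $\pi_j$. We claim that for continuous $\phi,\psi$ and fixed $k\geq1$,
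\[
\int\phi(x_0)\big(\psi(x_k)-\Pi_{k-1}\psi(x_{k-1})\big)\,d\!\vol\longrightarrow0.
\]
At time $-2$, foliate small cubes by lines that are uniformly transverse to the fibers of $\pi_{-2}$ on $K_\eta$. Take a point whose steps $-2,\dots,k-1$ are good. For it, $k-1$ is a hyperbolic time. In its line take the dyadic square that contains it and has side comparable to $M/L_k$.

By Lemma~\ref{hyp}(iii), on this square $x_0$ and $x_{k-1}$ are constant up to $o(1)$, while $x_k$ sweeps out uniformly a square of side $\asymp M$ in the universal cover of a fiber. So the integrand has mean $O(1/M)+o(1)$ on it. The maximal such squares are disjoint and cover all these points. Letting $N\to\infty$, then $M\to\infty$, then $\eta\to0$ proves the claim.

By induction and approximation in $L^2$, the integral of $\phi(x_0)\psi(x_k)$ tends to $\langle\phi,\Pi_0\cdots\Pi_{k-1}\psi\rangle$. A function fixed by both projections is locally constant on $X\setminus R$, hence constant. By von Neumann's theorem on alternating projections, the limiting covariances therefore tend to $0$ as $k\to\infty$. Apply Chebyshev's inequality to the averages of a continuous $\phi$ with $0\leq\phi\leq\mathbf 1_W$ and $\int\phi>2/3$.
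\end{proof}

\section{Completion of the proofs}\label{sec:end}

\subsection{Trapped times control the defect}
Fix a horizon $n$. A time $t$ is \emph{right-regular} if $D[t,t+m]\leq\delta m$ for all $m\leq n$. \emph{Left-regular} times are defined symmetrically. A time is \emph{trapped} if it is neither. Let $p_n$ be the probability that $0$ is trapped.

Call a step \emph{exceptional} if it belongs to an interval with a cancellation. By Proposition~\ref{cancel}, this has probability at most $\sum_mm(m+1)\theta_N^m=o(1)$. Put
\[
y_t=b_t+(A+1)\mathbf 1_{t\text{ trapped}}+\mathbf 1_{t\text{ exceptional}},\qquad K=(A+2)/\delta.
\]

\begin{lemma}\label{control}
If $|I|\leq n$, then $D(I)\leq K\sum_Iy_t+o(|I|)$.
\end{lemma}

\begin{proof}
Let $I=[i,j]$, and suppose first that $D(I)\geq|I|/80$. We claim that $\sum_Iy_t\geq\delta|I|$. This gives $D(I)\leq\sum_Ic_t\leq K\sum_Iy_t$.

Suppose that the claim fails. By \eqref{def} there is a bad step in $I$, so $\delta|I|\geq A+1$. Let $t_1$ be the last left-regular time in $[i,j]$, or $i$ if there is none. Let $t_2$ be the first right-regular time in $(t_1,j]$, or $j$ if there is none. All times strictly between $t_1$ and $t_2$ are trapped, so
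\[
\sum_{[t_1,t_2]}c_t\leq A+1+\sum_Iy_t\leq2\delta|I|.
\]
Hence $D[i,t_1]\leq\delta|I|$ and $D[t_1,j]\leq D[t_2,j]+4\delta|I|\leq5\delta|I|$. So $I$ has a cancellation and all its steps are exceptional. This is a contradiction.

For general $I$ we use induction on $|I|$, the case $|I|=1$ being clear. Suppose that there is an interior time $t$ such that $D(I')\leq|I'|/10$ for all $I'\subset I$ having $t$ as an endpoint. By Lemma~\ref{contract}, the two contracted directions at $t$ are close to the two fibers. So \eqref{angle} gives $D(I)\leq D[i,t]+D[t,j]+o(1)$, and the induction applies, with one error $o(1)$ per cut.

If there is no such $t$, the covering fact gives subintervals with disjoint interiors and total length at least $|I|/8$, each with $D(I')>|I'|/10$. Then $D(I)>|I|/80$, and we are in the first case.
\end{proof}

\subsection{The recursion}
\begin{proposition}\label{boot}
Fix $W$ and a sufficiently small $\ve>0$. One can choose $\eta$ so that, for $N$ large and all $n$, we have $p_n\leq2\ve$, $\bE y_0\leq C\ve$ and $\bP(G_n^\pm)\leq C\ve$. Here $C$ depends only on $(\alpha_j)$.
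\end{proposition}

\begin{proof}
Choose $J$ so that the probability in Lemma~\ref{visits} is below $\ve/2$ for large $N$. Put $n_*=\lceil1000(J+1)(A+1)/\delta\rceil$. Call the orbit \emph{tame} if $\sum_{|t|\leq m}b_t\leq m/n_*$ for all $m\geq1$. A tame orbit has no bad step with $|t|\leq n_*$. By \eqref{cost} and the maximal ergodic inequality, we can choose $\eta$ so that for large $N$
\[
\bP(\text{not tame})\leq\ve/2,\qquad\bE y_0\leq(A+1)p_n+\ve.
\]
If $n\leq n_*$, then \eqref{def} shows that $0$ is not trapped on a tame orbit, so $p_n\leq\ve$. Now let $n\geq n_*$.

For $m\leq n+J+1$, Lemma~\ref{control} gives
\[
D[0,m]\leq K\sum_{[0,m]}y_t+\frac{\delta m}{100}+o(m).
\]
When $m>n$ we have used that the extra steps add at most twice their cost. The same bound holds backward. By the maximal ergodic inequality,
\begin{equation}\label{max}
\bP(G^\pm_{n+J+1})\leq\frac{4K}{\delta}\big((A+1)p_n+\ve\big).
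\end{equation}

Suppose that the orbit is tame and that $0$ is trapped for the horizon $n+1$. Let $m$ be minimal with $D[0,m]>\delta m$. Then $n_*<m\leq n+1$. By tameness and \eqref{cost}, the last step adds at most $\delta m$ to the defect. So $D[0,j]\leq2\delta j$ for all $j\leq m$. The same is true on the negative side.

Now move the origin to any $t\in[0,J)$, keeping the two far endpoints. Intervals inside $[-n_*,n_*]$ have only good steps. For longer intervals the move changes the defect by at most $2J(A+1)\leq\delta n_*/500$. It follows that both $B^+_{n+J+1}$ and $B^-_{n+J+1}$ hold at time $t$.

Outside an event of probability $\ve/2$, at least half of these $t$ have $x_t\in W$. By stationarity, Proposition~\ref{product} and \eqref{max},
\[
p_{n+1}\leq\ve+2\,\bP\big(x_0\in W,\ B^+_{n+J+1},\ B^-_{n+J+1}\big)\leq\ve+C_0(p_n+\ve)^2.
\]
The constant $C_0$ depends on $W$ and $(\alpha_j)$, but not on $\ve$, $J$ or $\eta$. If $9C_0\ve\leq1$, induction gives $p_n\leq2\ve$ for all $n$. The other two bounds follow.
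\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{words}]
By Lemma~\ref{control} and Proposition~\ref{boot}, $\bE D[0,m]/m\leq KC\ve+o(1)$ for all $m$. With \eqref{cost} this gives
\[
\bE\Big|\gamma(0,m)-\sum_{[0,m]}\alpha_t\Big|\leq(C'\ve+o(1))\,m.
\]
Let $m\to\infty$. Since $\ve$ is arbitrary, (i) follows.

Pesin's formula \cite{Pe} gives $h_{\vol}(f_N)=2\int\chi_{f_N}\,d\!\vol$. By Gromov's theorem \cite{Gr}, $h_{\rm top}(f_N)$ is at most the logarithm of the spectral radius of $f_N^*$ on $H^2$. This is at most $2\sum_{j<p}\log|a_j|+O(1)$. Since $h_{\vol}\leq h_{\rm top}$, we obtain (ii).

For (iii), let $\mathcal G\subset X$ be the complement of all the events $G_n^\pm$, for the origin of time that defines $f_N$. Its volume is at least $1-2pC\ve$. Let $x\in\mathcal G$ lie in a bidisc of $W$. As $m\to\infty$, the central leaves of Lemma~\ref{tube} have a limit point, which is a graph over $\bD_{2r}$ through $x$. Its forward images shrink exponentially, so it lies in the stable manifold of $x$. Likewise $x$ has an unstable graph. Any stable graph crosses any unstable graph of the same bidisc transversally.

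We now use Hopf's argument, with the absolute continuity of the stable and unstable laminations \cite{Pe,BP}. For every $k\geq1$, almost all points of $\mathcal G$ in one bidisc belong to a single ergodic component of $f_N^k$. The set $W$ is connected, and for small $\ve$ any two overlapping bidiscs share a subset of $\mathcal G$ of positive volume. So $\mathcal G\cap W$ lies, up to a null set, in one ergodic component of each $f_N^k$. This component has nonzero exponents and volume larger than $1/2$.

By Pesin's spectral decomposition \cite{Pe}, the component for $f_N$ is a cycle of pieces of equal volume, on which the return map is Bernoulli. One piece has volume larger than $1/2$, so there is only one. Finally let $\vol(W)\to1$ and $\ve\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A parabolic automorphism of a projective K3 surface preserves a genus one fibration $\pi$, and some power $g$ of it is a twist; see \cite{Ca3}. Let $\phi\in\Gamma$ be loxodromic. It fixes no nonzero integral isotropic class of type $(1,1)$. So $h=\phi g\phi^{-1}$ is a twist along a different fibration. Apply Theorem~\ref{words} to $h^{N^4}g^{N^3}h^{N^2}g^N\in\Gamma$.
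\end{proof}

\begin{proof}[Proof of Corollaries~\ref{rank} and~\ref{gap}]
By a theorem of Nikulin \cite{Ni}, a projective K3 surface of Picard number at least $6$ with infinite automorphism group has a genus one fibration with infinite automorphism group. Such a fibration has a twist, which is parabolic, so Theorem~\ref{main} gives Corollary~\ref{rank}.

In Corollary~\ref{gap} the supremum is $1$ by Theorem~\ref{main}. If it were attained, $\vol$ would be the measure of maximal entropy of a loxodromic automorphism. By \cite{CD,FT}, $X$ would then be bimeromorphic to a finite quotient of a torus.
\end{proof}

\begin{thebibliography}{CDu}
\bibitem[BP]{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.
\bibitem[Ca1]{Ca1} S. Cantat, \emph{Dynamique des automorphismes des surfaces complexes compactes}, Ph.D. thesis, ENS Lyon, 1999.
\bibitem[Ca2]{Ca2} S. Cantat, \emph{Dynamique des automorphismes des surfaces K3}, Acta Math. 187 (2001), 1--57.
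\bibitem[Ca3]{Ca3} S. Cantat, \emph{Dynamics of automorphisms of compact complex surfaces}, in Frontiers in complex dynamics, Princeton University Press, 2014.
\bibitem[CDu]{CDu} S. Cantat and R. Dujardin, \emph{Hyperbolicity for large automorphism groups of projective surfaces}, J. \'Ec. polytech. Math. 12 (2025).
\bibitem[CD]{CD} S. Cantat and C. Dupont, \emph{Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. 22 (2020), 1289--1351.
\bibitem[Cao]{Cao} J. Cao, \emph{Dynamics on projective K3 surfaces: Herman rings}, arXiv:2609.38013.
\bibitem[FT]{FT} S. Filip and V. Tosatti, \emph{Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics}, Amer. J. Math. 143 (2021), 1431--1462.
\bibitem[Gr]{Gr} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003), 217--235.
\bibitem[Ni]{Ni} V. V. Nikulin, \emph{Elliptic fibrations on K3 surfaces}, Proc. Edinb. Math. Soc. 57 (2014), 253--267.
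\bibitem[OAI]{OAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint, September 2026, \url{github.com/openai/math}.
\bibitem[Pe]{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977), 55--114.
\bibitem[Sch]{Sch} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, in Seminar on nonlinear partial differential equations, Springer, 1984, 321--358.
\bibitem[Sl]{Sl} S. Slijep\v{c}evi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.
\bibitem[To]{To} V. Tosatti, \emph{Ricci-flat metrics and dynamics on K3 surfaces}, Boll. Unione Mat. Ital. 14 (2021), 191--209.
\end{thebibliography}

\end{document}
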